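\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\Phi}

\begin{document}
\title{Expansive flows of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a non-wandering expansive flow on a closed four-manifold is topologically Anosov, and that the fundamental group has exponential growth. Recurrence is needed: $S^1\times S^3$ carries a robustly expansive flow. For robustly expansive flows, the virtually infinite cyclic groups are the only possible exceptions to exponential growth.
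\end{abstract}

\section*{Introduction}

In low dimensions expansiveness determines the local form of a dynamical system. Hiraide and Lewowicz \cite{Hi,Le} proved that an expansive homeomorphism of a closed surface is conjugate to an Anosov or pseudo-Anosov map. Paternain \cite{Pa} and Inaba and Matsumoto \cite{IM} obtained the analogous result for flows of closed three-manifolds, and Paternain deduced that the fundamental group of such a manifold has exponential growth. The one-sided problem was solved on all compact metric spaces by Artigue \cite{Ar}: a positive expansive flow without singular points is a finite union of periodic orbits.

Here we take up the two-sided problem in the next dimension. Let $M$ be a closed connected four-manifold. We prove three results.
\begin{enumerate}
\item Every non-wandering expansive flow on $M$ is topologically Anosov (Theorem \ref{teoAnosov}). If there is such a flow, then $\pi_1(M)$ has exponential growth (Theorem \ref{teoGrowth}). The flow is only assumed to be continuous.
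\item There is a smooth, robustly expansive flow on $S^1\times S^3$ (Theorem \ref{teoExample}). Thus Paternain's growth theorem is false in dimension four.
\item If $M$ carries a robustly expansive flow, then $\pi_1(M)$ has exponential growth or has an infinite cyclic subgroup of finite index (Theorem \ref{teoRobust}).
\end{enumerate}
For instance, $T^4$ and $S^2\times T^2$ have zero Euler characteristic but admit no expansive flow that is transitive, volume preserving or robustly expansive. Four is the only dimension greater than two in which non-wandering expansive flows must be topologically Anosov (Remark \ref{sharp}). We do not know whether the alternative in (3) holds for expansive flows that are neither non-wandering nor robustly expansive.

Let us explain the difficulty in (1). Through each point of a cross section there pass a stable and an unstable continuum. If the section is a surface, plane topology makes these continua cross each other. In a three-dimensional section one needs a stable or unstable set that separates. In the work on homeomorphisms of three-manifolds, such sets come from additional hypotheses. Vieitez \cite{V1} assumes that topologically hyperbolic periodic points are dense, as do Artigue, Brum and Potrie \cite{ABP} in higher dimensions. In \cite{V2} Vieitez treats non-wandering $C^{1+\theta}$ diffeomorphisms by Pesin theory. When there are wandering points, local stable sets need not even be locally connected \cite{Ar3}.

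We find a separating set by dimension theory (Section \ref{secdim}). Long orbit segments form a five-dimensional family. In the limit, a small connected part of this family lies in the product of a weak stable set and a weak unstable set. So one of them, say the unstable one, has dimension three and separates locally. In Section \ref{secsep} a degree argument shows that stable continua enter every side of it. This makes separation at a fixed scale a closed condition. In Section \ref{secnw} we show that the frontier of the invariant set on which it holds is positive expansive. By Artigue's theorem this frontier is too small to disconnect $M$, and so separation holds everywhere. The same theorem leaves finitely many orbits with three or more sides, and we then exclude them. The ordering of separating sets, and this way of dealing with singularities in two steps, follow \cite{V1,ABP}. In Section \ref{secgroup} we obtain the growth of $\pi_1(M)$ by the method of Plante and Thurston \cite{PT}.

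Results (3) and (2) are proved in Sections \ref{secrobust} and \ref{secexample}. The example is modelled on the quasi-Anosov diffeomorphism of Franks and Robinson \cite{FR}. For diffeomorphisms of three-manifolds the attractors leave a copy of $\Z^3$ in the fundamental group \cite{RUV,FRH}. For a flow, one saddle orbit can kill the whole group carried by the attractor. This turns its neighborhood into a twice punctured Cappell--Shaneson sphere.

The conclusion of (1) cannot be improved to a suspension. Fenley, Mann and Potrie \cite{FMP} recently constructed Anosov flows on four-manifolds that are not orbit equivalent to suspensions.

\section{Cross sections and plaques}\label{secplaques}

In this section we fix notation and recall the basic properties of local stable sets. Throughout the paper $(M,\dist)$ is a closed connected topological four-manifold and $\phi$ is a continuous flow on it.

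\begin{df}[\cite{BW}]
The flow $\phi$ is \emph{expansive} if for each $\epsilon>0$ there is $\delta>0$ with the following property. If $h\colon\R\to\R$ is continuous, $h(0)=0$ and $\dist(\phi_tx,\phi_{h(t)}y)<\delta$ for all $t\in\R$, then $y=\phi_tx$ for some $|t|<\epsilon$.
\end{df}

Assume that $\phi$ is expansive. It has no singular points, so there is $a>0$ with $\phi_ax\neq x$ for all $x$. Following Whitney \cite{Wh}, put
\[
\theta_x(y)=\int_0^a\big(\dist(\phi_ty,x)-\dist(\phi_tx,x)\big)\,dt.
\]
The derivative of $\theta_x$ along the flow is $\dist(\phi_ay,x)-\dist(y,x)$, which is uniformly positive for $y$ near $x$. Hence there are $r,\tau>0$ such that $H_x=\{y\in B_r(x):\theta_x(y)=0\}$ is a cross section through $x$: the flow identifies $H_x\times(-\tau,\tau)$ with an open subset of $M$. The projection $\pi_x(y)\in H_x$ is defined and continuous for $(x,y)$ near the diagonal.

Write $N_b(x)=H_x\cap B_b(x)$. By projecting small Euclidean balls we see that sections are locally connected. We also see that for each $b>0$ there is $b'>0$, independent of $x$, such that $N_{b'}(x)$ lies in a connected open subset of $N_b(x)$ and the inclusion $N_{b'}(x)\to N_b(x)$ is null-homotopic.

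Let $\Psi_x^t$ be the holonomy of the flow from $H_x$ to $H_{\phi_tx}$. Then $(x,y)\mapsto(\phi_tx,\Psi^t_xy)$ is a local flow on the space of pairs with $y\in H_x$; compare \cite{Ar2}. We say that $y$ \emph{follows $x$ within $b$} on an interval $I\ni0$ if $\Psi^t_x\pi_xy$ is defined and at distance at most $b$ from $\phi_tx$ for all $t\in I$. Fix a small $c>0$. By expansiveness, if $y$ follows $x$ within $c$ on $\R$, then $\pi_xy=x$. We can also assume that, while $y\in H_x$ follows $x$ within $c$,
\begin{equation}\label{times}
\Psi^t_xy=\phi_{h(t)}y\quad\hbox{with}\quad |h(t)-t|\leq(1+|t|)/2.
\end{equation}

\begin{lemma}\label{basic}
For each $b>0$ there are $b',T>0$ such that the following hold for $y\in H_x$.
\begin{enumerate}
\item If $y$ follows $x$ within $c$ on $[-T,T]$, then $\dist(x,y)<b$.
\item If $y$ follows $x$ within $c$ on a closed interval $I$, and the distance is less than $b'$ at the finite endpoints of $I$, then $y$ follows $x$ within $b$ on $I$.
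\end{enumerate}
\end{lemma}

\begin{proof}
A limit of counterexamples to (1) would contradict the choice of $c$. For (2), use (1) at the times farther than $T$ from the endpoints, and uniform continuity at the other times.
\end{proof}

Write $y\sim_sx$ if $y$ follows $x$ within $c$ on $[0,\infty)$, and $y\sim_ux$ if it does so on $(-\infty,0]$. These relations are closed. If $y$ and $z$ both follow $x$ closely enough, then projecting the orbit of $z$ to the sections along the orbit of $y$ shows that $z$ follows $y$ within $c$. Together with Lemma \ref{basic}, this gives $\rho\in(0,c)$ with the following properties.
\begin{itemize}
\item[(P1)] On balls of radius $2\rho$ both relations are equivalence relations, and points of a short orbit segment are equivalent.
\end{itemize}
The classes in $N_\rho(x)$ are called \emph{stable} and \emph{unstable plaques}. We denote those containing $y$ by $s(y)$ and $u(y)$. By (P1), projections between nearby sections respect plaques.
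\begin{itemize}
\item[(P2)] A stable and an unstable plaque have at most one common point.
\item[(P3)] On the set of points of $H_x$ that follow $x$ within $\rho$ between the times $0$ and $t$, the map $\Psi_x^t$ and its inverse preserve both relations.
\item[(P4)] Points of a stable plaque have the same $\omega$-limit set.
\end{itemize}

We will use the main theorem of \cite{Ar} in the following form.

\begin{lemma}\label{finite}
Let $\Lambda$ be a compact invariant set that is not a finite union of periodic orbits. Then there are $z\in\Lambda$ and points $x_k\to z$ of $\Lambda\cap H_z$ lying in pairwise different unstable plaques. The same holds for stable plaques.
\end{lemma}

\begin{proof}
Suppose not. As plaques are closed, each $z\in\Lambda$ has a neighborhood in $\Lambda$ whose points satisfy $y\sim_uz$. By compactness, any two sufficiently close points of $\Lambda$ are related by $\sim_u$. If moreover their positive orbits stay close after a reparameterization, they lie in a short orbit segment. So $\phi|_\Lambda$ is positive expansive, and $\Lambda$ is a finite union of periodic orbits by \cite{Ar}.
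\end{proof}

The next lemma is due to Lewowicz \cite{Le} for homeomorphisms and to Paternain \cite{Pa} for flows. We include a proof in our setting. Frontiers are taken in the section.

\begin{lemma}\label{continua}
Plaques have empty interior in their sections. There is $\rho_1\in(0,\rho)$ such that, if $O\subset N_{\rho_1}(x)$ is open and $y\in O$, then each of $s(y)$ and $u(y)$ contains a continuum in $\overline O$ joining $y$ to $\Fr O$.
\end{lemma}

\begin{proof}
Take $b'<\rho$ from Lemma \ref{basic} for $b=\rho/2$. Let $C_T$ be the component of $x$ in the compact set of points of $H_x$ that are within $b'/2$ of $x$ and follow $x$ within $\rho$ on $[-T,0]$. If every $C_T$ has a point at distance $b'/2$ from $x$, then $\bigcap C_T\subset u(x)$ is a continuum with such a point.

Otherwise $C_T\subset N_{b'/2}(x)$ for large $T$. By Lemma \ref{basic}(2), the set $\Psi_x^{-T}C_T$ is then open and closed relative to $N_{b'}(\phi_{-T}x)$. So it contains $N_{b''}(\phi_{-T}x)$ for a uniform $b''>0$. In the limit, $N_{b''}(z)\subset s(z)$ for all $z\in\alpha(x)$. By Lemma \ref{finite}, $\alpha(x)$ is a periodic orbit. It attracts a neighborhood and is Lyapunov stable, so $x$ lies on it.

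Points of attracting periodic orbits are isolated in a section. If a stable plaque had an interior point, it would therefore have an interior point lying in a nondegenerate unstable continuum, against (P2). So stable plaques have empty interior, and there are no attracting periodic orbits. Thus every point lies in an unstable continuum of uniform size. The last assertion follows by projecting this continuum and applying the boundary bumping theorem \cite{Na}. Reversing time completes the proof.
\end{proof}

\section{Dimension}\label{secdim}

The aim of this section is to find a plaque that separates. We use covering dimension, and the following facts about a compact Hausdorff space $Z$ \cite{En}. It has dimension less than $m$ if and only if every map from a closed subset to $S^{m-1}$ extends to $Z$. Its dimension is the supremum of the dimensions of its components, and the maximum of the dimensions of the members of any finite closed cover. A map from $Z$ to a compact metric space with totally disconnected fibers does not lower dimension.

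\begin{lemma}\label{limitdim}
Let $Q$ be an $m$-cube, $Y$ a compact metric space, $g_n\colon Q\to Y$ continuous maps, and $\eta>0$. There are $n_k\to\infty$ and continua $C_k\subset Q$ such that the graphs of $g_{n_k}|_{C_k}$ have diameter at most $\eta$ and converge, in the Hausdorff distance, to a set of dimension at least $m$.
\end{lemma}

\begin{proof}
Extend $G(n,q)=(q,g_n(q))$ to the Stone--\v Cech compactification of $\N\times Q$, and let $Z$ be the remainder. Let $Z\to Z'\to Q\times Y$ be the monotone--light factorization of $G|_Z$. Thus $Z'$ is the compact Hausdorff space of components of the fibers. Denote by $p$ the maps to $Q$ induced by $G$.

We claim that $\dim Z'\geq m$. Otherwise the restriction of $p$ to $p^{-1}(\partial Q)\subset Z'$ extends to a map $Z'\to\partial Q$. In the compactification this gives a map $Z\cup p^{-1}(\partial Q)\to\partial Q$ that equals $p$ on $p^{-1}(\partial Q)$. It extends to a neighborhood, which contains $\{n\}\times Q$ for large $n$. We would obtain a retraction of $Q$ onto $\partial Q$, which is impossible.

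Cover $Q\times Y$ by finitely many closed sets of diameter less than $\eta/3$. The preimage in $Z'$ of one of them has a component of dimension at least $m$. Its preimage in $Z$ is a continuum $C$, and $L=G(C)$ has dimension at least $m$. Let $A_n$ be the set of $q\in Q$ such that $G(n,q)$ is within $\eta/3$ of $L$. Then $C$ lies in the closure of $\bigcup_n\{n\}\times A_n$.

Let $D_1,\dots,D_j$ be closed balls centered at points of $L$. For infinitely many $n$, some component of $A_n$ has an image under $G(n,\cdot)$ that meets every $D_i$. If not, then for large $n$ we can partition $A_n$ into closed sets $A_n^i$, where the image of $A_n^i$ misses $D_i$. The sets $\bigcup_n\{n\}\times A_n^i$ have disjoint closures in the compactification. One of these closures contains $C$, so $L$ misses the center of some $D_i$, a contradiction.

Apply this to the balls of radius $1/k$ centered at a finite $1/k$-dense subset of $L$. We obtain $n_k$ and $C_k$. A subsequence of the graphs converges to a set containing $L$.
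\end{proof}

\begin{df}
A point $x$ has \emph{at least $m$ sides} if there are an open neighborhood $O$ of $x$ in $H_x$ and a locally constant function $\chi\colon O\setminus u(x)\to\Z$ having $m$ values that are each taken arbitrarily near $x$.
\end{df}

By projection, any section through $x$ can be used in this definition.

\begin{prop}\label{exists}
After reversing time if necessary, some unstable plaque contains uncountably many points with at least two sides.
\end{prop}

\begin{proof}
Let $I^4\subset M$ be a cube. Apply Lemma \ref{limitdim}, with a small $\eta$, to
\[
Q=I^4\times[1,2],\qquad g_n(x,\theta)=\phi_{n^\theta}x.
\]
Choose $(x_k,\theta_k)\in C_k$, and put $t_k=n_k^{\theta_k}$ and $y_k=\phi_{t_k}x_k$. Let $E$ be the set of $(x,\theta)\in C_k$ such that $x$ follows $x_k$ within $c$ on $[0,t_k]$ and
\[
\Psi^{t_k}_{x_k}\pi_{x_k}x=\phi_hx\quad\hbox{with}\quad|h-n_k^\theta|\leq\tau/2,
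\]
where $h$ is the time elapsed along the holonomy. The set $E$ is closed and nonempty.

If $(x,\theta)\in E$, then $\phi_hx$ is the projection to $H_{y_k}$ of $g_{n_k}(x,\theta)$, a point within $\eta$ of $y_k$. For small $\eta$ it follows that $|h-n_k^\theta|<\tau/4$ and, by Lemma \ref{basic}(2), that $x$ follows $x_k$ within $c/2$. Hence $E$ is open, and $E=C_k$.

By (\ref{times}), the ratios $n_k^\theta/t_k$ are bounded away from $0$ and $\infty$. So $\theta-\theta_k\to0$ uniformly on $C_k$. We may assume that $(x_k,\theta_k,y_k)\to(x_*,\theta_*,y_*)$. The limit of the graphs then lies in $W^s\times\{\theta_*\}\times W^u$, where $W^s$ and $W^u$ are the classes of $x_*$ and $y_*$ for $\sim_s$ and $\sim_u$ in the closed $\eta$-balls about them. Therefore
\[
\dim W^s+\dim W^u\geq5.
\]
Reversing time, suppose that $\dim W^u\geq3$. This set has empty interior by Lemma \ref{continua}.

By Alexandroff's theorem \cite{Al}, a compact nowhere dense set of dimension three in a four-manifold disconnects arbitrarily small open coordinate balls. Let $V$ be such a ball, and let $W$ be the class of $y_*$ for $\sim_u$ in $B_\rho(y_*)$. It contains $W^u$ and is nowhere dense, so $V\setminus W$ is the disjoint union of two nonempty open sets $V_1,V_2$.

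The set $F=V\cap\overline{V_1}\cap\overline{V_2}\subset W$ disconnects $V$. A countable union of arcs cannot do so, and hence $\pi_{y_*}F\subset u(y_*)$ is uncountable. Since $W$ is locally a union of orbit segments, the partition into $V_1$ and $V_2$ descends to a section near each point of $F$. Thus every point of $\pi_{y_*}F$ has at least two sides.
\end{proof}

\section{Separation}\label{secsep}

In this section we pass from separation near a point to separation at a fixed scale. Choose $\rho_2<\rho_1$ so small that the points of $u(x)\cap\overline{N_{\rho_2}(x)}$ follow $x$ within $\rho/2$ on $(-\infty,0]$. Then choose $\epsilon,\delta>0$ so that the inclusions
\[
N_\epsilon(x)\to N_{\rho_2}(x),\qquad N_{3\delta}(x)\to N_{\epsilon/2}(x)
\]
are null-homotopic for all $x$. We abbreviate $N(x)=N_\epsilon(x)$. A set is \emph{adjacent} to the points of its closure.

\begin{df}
The \emph{valence} $v(x)$ is the number of components of $N(x)\setminus u(x)$ that are adjacent to $x$.
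\end{df}

\begin{lemma}\label{crossing}
Suppose that $N(x)\setminus u(x)$ is the disjoint union of open sets $V_1,V_2$, both adjacent to $x$. Then $s(x)\cap(V_1\cup\{x\})$ contains a continuum in $\overline{N_\delta(x)}$ that joins $x$ to a point at distance $\delta$.
\end{lemma}

\begin{proof}
Put $P=u(x)\cap N(x)$ and $F=(V_1\cup P)\cap\overline{N_\delta(x)}$. Suppose that the component of $x$ in the compact set $s(x)\cap F$ has no point at distance $\delta$. Then there is an open set $O\ni x$ with $\overline O\subset N_\delta(x)$ and $s(x)\cap F\cap\Fr O=\emptyset$. The set
\[
O'=\{y\in O:s(y)\cap F\cap\Fr O=\emptyset\}
\]
is open and contains $x$.

Let $y\in O'\cap V_1$. By Lemma \ref{continua}, a continuum in $s(y)\cap\overline O$ joins $y$ to $\Fr O$. It arrives at a point outside $F$, hence in $V_2$. So it meets $P$ at a point $R(y)$. This point is unique by (P2), and it lies in $O'$. Define $R(y)=y$ for $y\in O'\setminus V_1$. Since $\sim_s$ is closed, $R\colon O'\to O'$ is continuous. It is proper, because for a compact set $D\subset O'$,
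\[
R^{-1}(D)=(D\setminus V_1)\cup\{y\in F\cap\overline O:s(y)\cap D\cap P\neq\emptyset\}.
\]

Let $W$ be the component of $x$ in $O'$. Then
\[
R\times\mathrm{id}\colon R^{-1}(W)\times(-\tau,\tau)\to W\times(-\tau,\tau)
\]
is a proper map of four-manifolds with connected target. It omits the points over $V_1\cap W$, so its degree modulo $2$ is zero. It is a homeomorphism over $V_2\cap W$, so its degree is one. Both sets are nonempty, and we have a contradiction.
\end{proof}

The continuum given by this lemma meets $u(x)$ only at $x$. Hence the component of $N(x)\setminus u(x)$ containing its far end is adjacent to $x$. Consequently, for $m\geq2$,
\begin{equation}\label{valence}
\begin{array}{l}
v(x)\geq m\hbox{ if some locally constant function on }N(x)\setminus u(x)\\
\hbox{has $m$ values that are each taken arbitrarily near }x.
\end{array}
\end{equation}

\begin{lemma}\label{propagation}
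If $x$ has at least $m\geq2$ sides, then $v(\phi_tx)\geq m$ for all large $t$.
\end{lemma}

\begin{proof}
Take $\chi\colon O\setminus u(x)\to\Z$ as in the definition. Put $z=\phi_tx$, $D=N_{\rho_2}(z)$ and $P=u(z)\cap D$. For large $t$, Lemma \ref{basic}(1) gives $\Psi_z^{-t}P\subset O$. By (P3), $\chi_1=\chi\circ\Psi_z^{-t}$ is defined and locally constant on $G\setminus P$, for some open neighborhood $G$ of $P$ in $D$.

Use $\chi_1$ as a transition function to glue $G\times\Z$ to $(D\setminus P)\times\Z$. We get a principal $\Z$-cover of $D$. It is trivial over $N(z)$, since $N(z)\to D$ is null-homotopic. A trivialization gives locally constant functions $\chi_2$ on $N(z)\setminus P$ and $\chi_3$ on $N(z)\cap G$, with $\chi_2=\chi_1+\chi_3$ on their common domain. As $\chi_3$ is constant near $z$, we can apply (\ref{valence}) to $\chi_2$.
\end{proof}

When $x_k\to z$, we identify $x_k$ and the subsets of $N(x_k)$ with their projections to $H_z$. Each compact subset of $N(z)$ then lies in $N(x_k)$ for large $k$. If it misses $u(z)$, it also misses $u(x_k)$ for large $k$.

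\begin{lemma}\label{limit}
Let $x_k\to z$ with $v(x_k)\geq m\geq2$. After passing to a subsequence, there are:
\begin{enumerate}
\item connected open sets $A_1,\dots,A_m\subset N_{3\delta}(z)$ whose closures lie in $m$ different components of $N(z)\setminus u(z)$, all adjacent to $z$;
\item continua $C_i^k\subset s(x_k)\cap N_{2\delta}(z)$ joining $x_k$ to $A_i$;
\item locally constant functions $\chi_k\colon N(x_k)\setminus u(x_k)\to\{1,\dots,m\}$ equal to $i$ on $A_i$ and on $C_i^k\setminus\{x_k\}$.
\end{enumerate}
In particular, the set $\{v\geq m\}$ is closed.
\end{lemma}

\begin{proof}
Choose components $V_1^k,\dots,V_m^k$ adjacent to $x_k$. Let $\chi_k$ be $i$ on $V_i^k$ and $1$ on all other components. Lemma \ref{crossing} gives continua $C_i^k\subset V_i^k\cup\{x_k\}$ with far ends $a_i^k$. We may assume that $a_i^k\to a_i$ and that $C_i^k$ converges to a continuum in $s(z)$. Since $a_i\neq z$, we have $a_i\notin u(z)$, and the component containing $a_i$ is adjacent to $z$.

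Let $A_i$ be a small connected neighborhood of $a_i$. For large $k$ its closure misses $u(x_k)$, so $\chi_k=i$ on $A_i$. If $A_i$ and $A_j$ were in the same component, a continuum in that component would join them. It would miss $u(x_k)$ for large $k$, which forces $i=j$.
\end{proof}

The next lemma says that two separating plaques are ordered.

\begin{lemma}\label{order}
In Lemma \ref{limit}, suppose that $m=2$ and that the plaques $u(x_k)$ are pairwise different. Then $\chi_k(x_l)\neq\chi_l(x_k)$ for all large $k\neq l$.
\end{lemma}

\begin{proof}
By symmetry, suppose that both values are $1$. On $N_{\epsilon/2}(z)$ let $g_k$ be the distance to $u(x_k)$, taken with a negative sign where $\chi_k=1$. The continuous function $g=g_k+\sqrt{-1}\,g_l$ has no zeros. Hence it has a continuous argument on $N_{3\delta}(z)$. It maps $A_1$ into the third quadrant and $A_2$ into the first.

On the connected set $A_1\cup C_1^k\cup C_2^k\cup A_2$, the function $g_k$ vanishes only at $x_k$, where $g_l<0$. So $g$ avoids the positive imaginary axis on this set, and the argument is larger on $A_2$ than on $A_1$. On $A_1\cup C_1^l\cup C_2^l\cup A_2$, the function $g$ avoids the positive real axis. So the argument is smaller on $A_2$ than on $A_1$, a contradiction.
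\end{proof}

\section{Non-wandering flows}\label{secnw}

In this section we assume that every point is non-wandering. Then the recurrent points, those with $x\in\omega(x)$, are dense. We choose the direction of time as in Proposition \ref{exists}.

\begin{prop}\label{everywhere}
We have $v(x)\geq2$ for all $x\in M$.
\end{prop}

\begin{proof}
Let
\[
U=\{x\in M:v(\phi_tx)\geq2\hbox{ for all }t\in\R\}.
\]
By Lemmas \ref{propagation} and \ref{limit}, $U$ is compact and invariant, and it contains the $\omega$-limit set of every point with at least two sides.

The set $U$ is not a finite union of periodic orbits. Indeed, let $p$ be periodic. If $\omega(y)$ is the orbit of $p$, then $\phi_ty\in s(p)\subset H_p$ for some $t$. For $y$ in a given unstable plaque, the pairs $(y,t)$ with $\phi_ty\in s(p)$ form a discrete set, by (P2) and (P3). So only countably many points of that plaque converge to the orbit of $p$. The claim now follows from Proposition \ref{exists}.

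We next show that the frontier $\Lambda$ of $U$ in $M$ is a finite union of periodic orbits. Otherwise take $x_k\to z$ in $\Lambda$ as in Lemma \ref{finite}, and apply Lemma \ref{limit} with $m=2$. Put $B=N_\delta(z)$. Cover the compact set $s(z)\cap\Fr B$ by finitely many connected open sets $E_j$ with compact closures in $N(z)\setminus u(z)$. For large $k$, the function $\chi_k$ is constant on each $E_j$. Passing to a subsequence, we may assume that these constants do not depend on $k$. Choose an open neighborhood $W\subset B$ of $z$ such that $s(y)\cap\Fr B\subset\bigcup E_j$ for all $y\in W$.

For large $l$ and $n$ consider the open set
\[
D_{l,n}=\{y\in W\setminus(u(x_l)\cup u(x_n)):\chi_l(y)\neq\chi_n(y)\}.
\]
Let $y\in D_{l,n}$. A continuum $C\subset s(y)\cap\overline B$ joins $y$ to $\Fr B$, and $\chi_l$ and $\chi_n$ agree at the point where it arrives. So one of these functions, say $\chi_l$, takes both values on $C$. Then $C$ meets $u(x_l)$ in exactly one point $w$. As $C$ is connected, both values are taken arbitrarily near $w$. Thus $w$ has at least two sides, and $\omega(y)=\omega(w)\subset U$. In particular the recurrent points of $D_{l,n}$ belong to $U$. They are dense in it, so $D_{l,n}$ lies in the interior of $U$.

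Take three large indices. Suppose that, for each of them $k$, the value $\chi_l(x_k)$ is the same for the other two indices $l$. By Lemma \ref{order} the three resulting values are pairwise different, which is impossible. So $x_k\in D_{l,n}$ for some labeling. This contradicts $x_k\in\Lambda$.

Finally, a finite union of periodic orbits does not disconnect $M$. The set $U\setminus\Lambda$ is nonempty, open and closed in $M\setminus\Lambda$. Therefore $U=M$.
\end{proof}

\begin{lemma}\label{singular}
The set $\Gamma=\{v\geq3\}$ is a finite, possibly empty, union of periodic orbits.
\end{lemma}

\begin{proof}
Let $x_k\to z$ be a sequence in $\Gamma$, and apply Lemma \ref{limit} with $m=3$. For large $k$ and $l$, the plaque $u(x_l)$ meets the union of the continua $C_i^k$ in at most one point. If $x_k\notin u(x_l)$, it misses two of these continua. Then $\chi_l$ is constant on their union, which meets two different sets $A_i$. This is impossible. So no convergent sequence in $\Gamma$ lies in pairwise different unstable plaques.

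Let $x\in\Gamma$. By Lemma \ref{propagation}, $\phi_tx\in\Gamma$ for large $t$. By Lemma \ref{finite}, $\omega(x)$ is the orbit of a periodic point $p$. The orbit of $x$ crosses $H_p$ at points of $s(p)\cap\Gamma$ converging to $p$. By the first paragraph, these points eventually lie in $u(p)$, and so equal $p$. Thus $x$ is periodic and its orbit lies in $\Gamma$. Now $\Gamma$ is compact and invariant, and Lemma \ref{finite} applies to it.
\end{proof}

\begin{lemma}\label{product}
If $v(z)=2$, then a neighborhood of $z$ in $H_z$ is homeomorphic to $\R^2\times\R$. The unstable plaques correspond to the sets $\R^2\times\{t\}$, and the stable plaques to the sets $\{x\}\times\R$.
\end{lemma}

\begin{proof}
Let $V_1,V_2$ be the two components adjacent to $z$. Consider sequences $y_k\to z$ and $y_k'\to z$, and apply Lemma \ref{limit} to both, marking the objects of the second with primes. Number them so that $A_i,A_i'\subset V_i$. A continuum in $V_i$ contains $A_i\cup A_i'$, so $\chi_k'=i$ on $A_i$ for large $k$. Hence $C_1^k\cup C_2^k\subset s(y_k)$ meets $u(y_k')$.

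It follows that, for all $y,y'$ near $z$, there is a point $[y,y']\in s(y)\cap u(y')\cap N_{2\delta}(z)$. It is unique and depends continuously on $(y,y')$. The bracket is therefore a homeomorphism from a neighborhood of $(z,z)$ in $u(z)\times s(z)$ onto a neighborhood of $z$. Its inverse is $y\mapsto([y,z],[z,y])$. In particular $s(z)$ is locally connected near $z$.

By Lemma \ref{crossing} there is a continuum $C\subset s(z)$ through $z$ with points $b_i\in V_i$. The argument above shows that, for $y\in s(z)$ near $z$, the plaque $u(y)$ separates $b_1$ from $b_2$ in $C$. By (P2), $y$ belongs to $C$ and separates $b_1$ from $b_2$ there. So a small compact connected neighborhood of $z$ in $s(z)$ is linearly ordered by the separation order of $C$. It is therefore an arc \cite[Chapter VI]{Na}. This arc meets both $V_1$ and $V_2$, so $z$ is not one of its ends.

Thus $z$ has a neighborhood $X$ in $u(z)$ such that $X\times\R^2$ is an open subset of $M$. Such an $X$ is a locally contractible homology manifold of dimension two. It is a surface by Wilder's theorem \cite[V.16.32]{Br}.
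\end{proof}

An expansive flow is \emph{topologically Anosov} if its local weak stable and weak unstable sets are the local leaves of two topologically transverse foliations that intersect along orbits; compare \cite{FMP}. Here the local weak sets are the classes of $\sim_s$ and $\sim_u$ in small balls.

\begin{teo}\label{teoAnosov}
Every non-wandering expansive flow on a closed connected four-manifold is topologically Anosov. One of its two foliations has codimension one.
\end{teo}

\begin{proof}
By Proposition \ref{everywhere} and Lemma \ref{product}, it is enough to prove that $\Gamma$ is empty. Suppose that $z\in\Gamma$. By Lemma \ref{singular}, all other points of $H_z$ near $z$ have product neighborhoods. So $s(z)$ has dimension at most one near $z$.

Let $B$ be a small connected open neighborhood of $z$ in $H_z$. A closed set of dimension at most two does not disconnect the four-manifold $B\times(-\tau,\tau)$. Hence $B\setminus s(z)$ is connected.

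By Lemma \ref{limit}, if $B$ is small enough, each $y\in B$ lies in a continuum of $s(y)\cap N_{2\delta}(z)$ that meets two components of $N(z)\setminus u(z)$. This continuum meets $u(z)$ in a single point $R(y)$. The map $R$ is continuous, and $R(y)=z$ only for $y\in s(z)$.

For $w\in u(z)\setminus\{z\}$ near $z$, let $\mathcal V(w)$ be the set of components of $N(z)\setminus u(z)$ adjacent to $w$. By Lemma \ref{product}, $\mathcal V(w)$ has at most two elements and is locally constant in $w$. Therefore $\mathcal V(R(y))$ does not depend on $y\in B\setminus s(z)$.

If $y\notin u(z)$, the component containing $y$ belongs to $\mathcal V(R(y))$, because the continuum can leave it only through $R(y)$. Each of the three or more components adjacent to $z$ contains points of $B\setminus s(z)$. This is a contradiction.
\end{proof}

\begin{obs}\label{sharp}
The theorem fails in dimension three, by suspending a pseudo-Anosov map of a surface of genus two. It fails in each dimension $n\geq5$, by suspending the product of that map with a hyperbolic automorphism of $T^{n-3}$.
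\end{obs}

\section{The fundamental group}\label{secgroup}

In this section we adapt the argument of \cite{PT} to topological foliations. A codimension one foliation has \emph{one-sided holonomy} if the holonomy germ of some loop in a leaf is the identity on one side but not on the other. Haefliger's theorem states that a codimension one foliation with a null-homotopic closed transversal has one-sided holonomy. For foliations of class $C^0$, see \cite[Chapter VII]{HH} and \cite{So}.

Given a finite cover by foliation charts, we say that a path has \emph{size} at most $n$ if it is a concatenation of $n$ paths, each contained in a chart.

\begin{lemma}\label{growth}
Consider a codimension one topological foliation of a closed manifold $X$, without one-sided holonomy.
\begin{enumerate}
\item A loop in a leaf whose holonomy has infinite order has infinite order in $\pi_1(X)$.
\item Suppose that there are a transverse arc $J$, finitely many local leaves, and $C>0$ with the following property. For every $k\geq1$, at least $2^k$ points of $J$ are joined to these local leaves by paths in leaves of size at most $Ck$. Then $\pi_1(X)$ has exponential growth.
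\end{enumerate}
\end{lemma}

\begin{proof}
The lifted foliation of the universal cover is transversely orientable, and it has no closed transversal by Haefliger's theorem. So a transverse arc meets each lifted leaf at most once. In particular the lifted leaves have trivial holonomy, which gives (1).

For (2), lift $J$ and the $2^k$ paths. The lifted paths lie in different leaves, so they end in different lifts of the given local leaves. All these lifts are reached from the lift of $J$ by chains of at most $Ck$ charts. Hence a ball of radius linear in $k$ in $\pi_1(X)$ has at least a fixed multiple of $2^k$ elements.
\end{proof}

\begin{lemma}\label{holonomy}
The codimension one foliation of Theorem \ref{teoAnosov} has no one-sided holonomy.
\end{lemma}

\begin{proof}
With our choice of time, this is the unstable foliation. The holonomy of a closed orbit is its return map on a stable arc, which has an isolated fixed point. So it suffices to prove the following: a loop $\ell$ in a leaf is either null-homotopic in the leaf, or has a power that is freely homotopic in the leaf to a closed orbit.

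Divide $\ell$ into small paths and push them backwards by the flow, each following the previous one. Let $b>0$. By Lemma \ref{basic}(1), the loop $\ell$ or its inverse is freely homotopic in its leaf to a loop of this form: an orbit segment from a point $w$ to $w_1=\phi_{-t}w$, with $t\geq0$, closed by a path of diameter less than $b$ in the local leaf of $w$. If $b$ is small and $t<\tau$, this loop is null-homotopic in the leaf.

Suppose that $t\geq\tau$. Since $w_1$ follows $w$ in the past, the backward orbit continues from $w_1$ to a point $w_2$ near $w_1$ in the same local leaf, and so on. Fix $n$. If $b$ is small enough, Lemma \ref{basic}(2) shows that $w_1,\dots,w_n$ are as close to $w$ as we wish, and each step takes time at least $\tau/2$. The segment from $w$ to $w_n$, closed in the local leaf, represents $\ell^{\pm n}$.

Choose $n$ large and then $b$ small. By Lemma \ref{basic}(1), the holonomy of the flow along this segment, followed by $\pi_w$, maps $u(w)\cap\overline{N_{\rho_2}(w)}$ into a small neighborhood of $w$ in the same set. By the same lemma its iterates shrink this set to a point. That point lies on a closed orbit homotopic in the leaf to $\ell^{\pm n}$.
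\end{proof}

\begin{teo}\label{teoGrowth}
If a closed connected four-manifold carries a non-wandering expansive flow, then its fundamental group has exponential growth.
\end{teo}

\begin{proof}
Fix a small $b>0$. Call an arc \emph{long} if it lies in a stable plaque and has diameter at least $b$. Take a finite cover by product charts, and finitely many sufficiently dense levels in each chart. We obtain finitely many local unstable leaves whose union meets every long arc.

A long arc contains two disjoint subarcs of diameter at least $b/3$. By Lemma \ref{basic}(1), two points of a stable plaque at a definite distance cannot follow each other for a long time in the past. So there is a uniform $T$ such that each of the two subarcs contains an arc that is carried onto a long arc by a backward holonomy of time at most $T$.

Start from a long arc $J$ and repeat this $k$ times. We obtain $2^k$ disjoint subarcs of $J$. By (\ref{times}), each contains a point whose backward orbit meets one of the chosen local leaves within a time linear in $k$. Lemmas \ref{growth} and \ref{holonomy} finish the proof.
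\end{proof}

\section{Robust expansiveness}\label{secrobust}

Now let $M$ be smooth, and allow wandering points. A $C^1$ vector field is \emph{robustly expansive} if all $C^1$-nearby fields generate expansive flows. It is \emph{quasi-Anosov} if it has no zeros and no nonzero normal vector has a bounded orbit under the linear Poincar\'e flow. Moriyasu, Sakai and Sun \cite{MSS} proved that these two properties are equivalent. They also proved that they hold if and only if the field has no zeros, satisfies Axiom A, and has weak stable and weak unstable manifolds whose tangent spaces meet only in the direction of the flow.

Consider such a field. By Lemma \ref{continua}, the strong stable dimension of a basic set is $1$ or $2$. By the condition on tangent spaces, this dimension cannot increase along an orbit that goes from one basic set to another. If it stays constant, the intersection is transverse. Hence there are no cycles. A filtration gives
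\[
M=P_+\cup P_-,\qquad\Sigma=\partial P_+=\partial P_-,
\]
where the flow crosses $\Sigma$ transversely into $P_+$, and $P_+$ contains exactly the basic sets of stable dimension one.

The maximal invariant set of $P_+$ carries no bounded orbit of nonzero normal vectors, and all its minimal sets have the same stable dimension. So it is hyperbolic \cite{SS}. The same holds for $P_-$ after reversing time.

The study of gaps in the next proof goes back to Newhouse and Plykin \cite{Ne,Pl}.

\begin{lemma}\label{piece}
Suppose that $M$ is orientable. Let $P$ be a component of $P_+$ whose boundary is nonempty and has only components with infinite fundamental group. Then these components are $\pi_1$-injective in $P$, and $\pi_1(P)$ has exponential growth.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the maximal invariant set of $P$. It is hyperbolic and is a union of weak unstable leaves. Its basin $\mathcal B$ deformation retracts to $P$ and is foliated by the strong stable lines of the points of $\Lambda$. We may pass to a cover of degree at most two and assume that these lines are oriented. This does not affect the conclusions, since a loop that is null-homotopic in $P$ lifts to the cover.

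\emph{Gaps.} Let $F_+$ be the set of points of $\Lambda$ whose open positive stable ray misses $\Lambda$, and define $F_-$ with the negative ray. By local product structure, $F_+$ is compact and invariant. Close points of $F_+$ lie in the same local unstable leaf, since otherwise the leaf of one would cross the positive ray of the other. As in Lemma \ref{finite}, $F_+$ is a finite union of periodic orbits, and so is $F_-$.

Suppose that $x\in\Lambda$ is isolated in $\Lambda$ on the positive side of its stable line. The free interval grows in the past, so the same argument gives $x\in W^u(\gamma)$ for some orbit $\gamma\subset F_+$. Conversely, every point of $W^u(\gamma)$ is isolated on that side.

For $y\in W^u(\gamma)\setminus\gamma$, let $h(y)$ be the next point of $\Lambda$ on its positive ray. We call the open segment between them a \emph{gap}. By local product structure, $h$ is a homeomorphism onto $W^u(\gamma')\setminus\gamma'$ for some orbit $\gamma'\subset F_-$. It commutes with the flow.

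These gaps, together with the free rays of $\gamma$ and $\gamma'$, form a connected open set $G$. The sets $G$ partition $\mathcal B\setminus\Lambda$. So the orbit space of $G$ is a component $\Sigma_0$ of $\partial P$, and every component arises in this way.

The leaf $W^u(\gamma)$ is orientable, hence homeomorphic to $S^1\times\R^2$. The orbit space of $W^u(\gamma)\setminus\gamma$ is a torus $T$. Thus $\Sigma_0$ is the union of $T\times(0,1)$ and two circles, and
\[
\pi_1(\Sigma_0)=\pi_1(T)/\langle m,m'\rangle,
\]
where $m$ and $m'$ are the meridians of $\gamma$ and $\gamma'$ in their leaves, compared by means of $h$. Both classes are primitive. Since the quotient is infinite, $m'=\pm m$. Therefore $\pi_1(\Sigma_0)=\Z$, and a generator is freely homotopic to $\gamma$ in $\mathcal B$.

\emph{Filling.} Let $V\subset W^u(\gamma)$ be a solid torus around $\gamma$ whose boundary is transverse to the flow. Then $h(\partial V)$ meets each orbit of $W^u(\gamma')\setminus\gamma'$ once, and so bounds a solid torus $V'$. As $m'=\pm m$, the map $h|_{\partial V}$ extends to a homeomorphism $V\to V'$.

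Let $K\subset G$ be the union of the free rays of $\gamma$ and $\gamma'$ and of the gaps over $\operatorname{int}V\setminus\gamma$. It is open and meets each orbit of $G$ in an interval, so it is homotopy equivalent to $\Sigma_0$. It is bounded by $V$, $V'$ and the gaps over $\partial V$. These three faces form a copy of $\partial(V\times[0,1])$, whose fundamental group is generated by $\gamma$.

For every $G$, remove $K$ from $\mathcal B$ and attach $V\times[0,1]$ along these faces. The remaining gaps have bounded length, so the result is a closed topological manifold $\widehat P$. The old and the new piece both have the fundamental group of their common boundary. By van Kampen's theorem, $\pi_1(\widehat P)=\pi_1(P)$.

The completion of each component of $\widehat P\setminus\Lambda$ is now a product $W^u(\gamma)\times[0,1]$. Outside $V$, its fibers are the closed gaps. Foliate it by suspending, over the generator of $\pi_1W^u(\gamma)$, an increasing homeomorphism of $[0,1]$ without interior fixed points. Together with the leaves of $\Lambda$, this gives a topological foliation of $\widehat P$.

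\emph{Holonomy.} The new leaves are simply connected. So are the leaves of $\Lambda$ that contain no periodic orbit. The fundamental group of any other leaf is generated by its periodic orbit. The holonomy of this orbit, and of each of its nonzero powers, has an isolated fixed point. On a free side this holds by construction. On a side where $\Lambda$ accumulates, it holds because the return map moves all nearby points of $\Lambda$, and hence all nearby gaps, towards the orbit. So there is no one-sided holonomy.

By Lemma \ref{growth}(1), each $\gamma$ has infinite order in $\pi_1(P)$. This proves injectivity.

The set $\Lambda$ contains an attracting basic set. It is not a periodic orbit, so it contains a suspended horseshoe. Take a periodic point $p\notin F_+\cup F_-$ with a transverse homoclinic orbit in this basic set. The coding of the associated horseshoe gives $2^k$ points on a short stable arc through $p$ whose backward orbits reach the local unstable leaf of $p$ in a time linear in $k$. Lemma \ref{growth}(2) gives exponential growth.
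\end{proof}

\begin{teo}\label{teoRobust}
If a closed connected four-manifold $M$ carries a robustly expansive vector field, then $\pi_1(M)$ has exponential growth or has an infinite cyclic subgroup of finite index.
\end{teo}

\begin{proof}
We may assume that $M$ is orientable. If $\Sigma$ is empty, the flow is Anosov of codimension one and \cite{PT} applies.

Suppose that $\Sigma$ is nonempty and that all its components have infinite fundamental group. Apply Lemma \ref{piece} to the components of $P_+$ and, reversing time, to those of $P_-$. Then $\pi_1(M)$ is the fundamental group of a graph of groups with injective edge maps. The vertex groups embed in it, and they have exponential growth.

It remains to consider a component of $\Sigma$ with finite fundamental group. A component $S$ of its preimage in the universal cover $\widetilde M$ is compact, has $H_1(S;\Q)=0$, and separates $\widetilde M$. Suppose that $S$ bounds a compact region $W$. The Mayer--Vietoris sequence gives $H_1(W;\Q)=0$. Since $S$ is connected, duality gives $H_3(W;\Q)=H^1(W,S;\Q)=0$. So the Euler characteristic of $W$ is positive. This is impossible, because the lifted field has no zeros and is transverse to $S$.

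Thus both sides of $S$ are noncompact, and $\pi_1(M)$ has at least two ends. By Stallings' theorem \cite{St}, it has an infinite cyclic subgroup of finite index or contains a nonabelian free group.
\end{proof}

\section{A flow on $S^1\times S^3$}\label{secexample}

In this section we show that the second case of Theorem \ref{teoRobust} occurs. We build an attracting flow on $S^3\times[0,1]$ and glue it to its time reversal.

Let $A$ be the inverse of the matrix
\[
\begin{pmatrix}0&1&0\\0&1&1\\1&0&0\end{pmatrix},
\]
whose characteristic polynomial is $x^3-x^2-1$. Then $A$ has an eigenvalue $\lambda\in(0,1)$ and two nonreal eigenvalues $\mu,\bar\mu$ with $|\mu|>1$. Surgery on the zero section of the mapping torus of $A\colon T^3\to T^3$ gives a homotopy sphere of Cappell and Shaneson \cite{CS}. For either framing it is diffeomorphic to $S^4$, by \cite[Example 3.1(a)]{Go} with $m=-1$.

\medskip
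\emph{The attractor.} Take linear coordinates $(w,z)\in\C\times\R$ near $0\in T^3$ in which $A(w,z)=(\mu w,\lambda z)$. Scale them so that they are defined on a ball of large radius. Choose a smooth non-increasing function $\nu(s)$ that equals $|\mu|$ near $0$ and $\lambda$ for $s\geq1$. We also require that $\nu'<0$ where $\nu=1$, and that $\nu+2s\nu'>0$. Replace $A$ near $0$ by
\[
f(w,z)=\big(\mu w,\ \nu(|w|^2+z^2)\,z\big).
\]
This is a diffeomorphism of $T^3$, isotopic to $A$ relative to $0$. It preserves the foliation by vertical lines and expands the quotient of the tangent bundle by the vertical direction.

On the ball $B=\{\nu>1\}$ the map $f$ increases the norm of every nonzero point, and $f(B)\supset B$. So $B$ lies in the basin of the source $0$, and so do the points of $\partial B$ with $w\neq0$. On the complement of this basin, the vertical derivative $\nu+2z^2\nu'$ is less than $1$. This complement is therefore a hyperbolic attractor with vertical stable direction. It attracts all points other than $0$.

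Suspend $f$, and remove a tubular neighborhood of the repelling orbit with boundary transverse to the flow. Call the resulting manifold $E$. Its boundary is the quotient of $\R^3\setminus\{0\}$ by $(w,z)\mapsto(\mu w,|\mu|z)$. Write $w=r\cos\psi\,e^{i\vartheta}$ and $z=r\sin\psi$, and put
\[
k=\frac{2\pi}{\log|\mu|},\qquad l=\frac{\arg\mu}{\log|\mu|},\qquad\alpha=k\log r,\qquad\beta=\vartheta-l\log r.
\]
Then $\partial E=S^1\times S^2$, with angle $\alpha$ on $S^1$, and latitude $\psi$ and longitude $\beta$ on $S^2$. The stable direction on $\partial E$ is spanned by
\begin{equation}\label{line}
r\partial_z=\sin\psi\,(k\partial_\alpha-l\partial_\beta)+\cos\psi\,\partial_\psi.
\end{equation}

\medskip
\emph{The saddle.} Let $(R,\alpha)$ be polar coordinates on $D^2$. On $D^2\times S^2$ consider the field
\[
R\partial_R-q(\psi)\partial_\psi+\partial_\beta,
\]
where $q$ is smooth, odd and positive on $(0,\pi/2)$, with $q=\psi$ near $0$ and $q=\cos\psi$ near $\pi/2$. It has two sources, at $R=0$ and $\psi=\pm\pi/2$. It also has a hyperbolic periodic orbit $\gamma=\{R=0,\psi=0\}$, with $W^u(\gamma)=\{\psi=0\}$.

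Glue this piece to $E$ along $R=1$, using collars given by the flows. This is a surgery on the zero section, so the result is $S^4$. Remove small round balls about the two sources, symmetrically under $\psi\mapsto-\psi$. We obtain a smooth field without zeros on $P\cong S^3\times[0,1]$. It enters $P$ through two spheres $S_+$ and $S_-$.

Every orbit in $P$ converges to $\gamma$ or to the attractor. At each point, the normal vectors with bounded positive orbit form a line $L$. By (\ref{line}), $L$ is transverse to $W^u(\gamma)$.

\begin{lemma}\label{twist}
There is a diffeomorphism $g$ of $S_+$, isotopic to the identity, such that $g_*L\neq L$ at every point.
\end{lemma}

\begin{proof}
The torus with coordinates $(\alpha,\beta)$ acts on $S_+$ in the standard way and preserves $L$. Outside the circle $R=0$, the flow identifies $S_+$ equivariantly with the part $\psi>0$ of $\partial E$. By (\ref{line}), $L$ is transverse to all two-dimensional orbits of the action, and tangent to the circle $\psi=\pi/2$.

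To study $L$ near the circle $R=0$, use the section $\psi=\psi_0$ with $\psi_0>0$ small. The point $(R,\alpha,\beta)$ of this section reaches $\partial E$ at latitude $\psi=\psi_0R$ and longitude $\beta-\log R$. The pull-back of (\ref{line}), multiplied by $\psi$, is
\[
\cos\psi\,(R\partial_R+\partial_\beta)+\psi\sin\psi\,(k\partial_\alpha-l\partial_\beta),\qquad\psi=\psi_0R.
\]
This field is smooth. On $R=0$ it equals $\partial_\beta$, which spans $L$ there.

So $L$ is spanned by a smooth invariant field $V$ that is tangent to the two circle orbits and transverse to all other orbits. Identify $S_+$ with the round sphere in $\C^2$. Choose the signs in $H=\pm\partial_\alpha\pm\partial_\beta$ so that this Hopf field is a positive multiple of $V$ on both circles.

Let $t\in[0,\pi/2]$ parameterize the orbits of the action. Let $\xi(t)\geq0$ be a smooth function with compact support in $(0,\pi/2)$, equal to $1$ wherever the angle between $V$ and $H$ is at least $\pi/8$. For $C>0$, let $\Theta$ move each point along $H$ for a time $F(t)$, where $F'=C\xi/dt(V)$. Then $\Theta$ is a diffeomorphism isotopic to the identity, and
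\[
\Theta_*V=V+C\xi H.
\]
For large $C$ this field makes an angle less than $\pi/4$ with $H$ everywhere.

The field $H$ is left or right multiplication by a unit imaginary quaternion. So some $J\in SO(4)$ carries it to a field everywhere orthogonal to $H$. Then $g=\Theta^{-1}J\Theta$ has the required properties.
\end{proof}

\begin{teo}\label{teoExample}
The manifold $S^1\times S^3$ carries a robustly expansive $C^\infty$ vector field.
\end{teo}

\begin{proof}
Let $P'$ be a copy of $P$ with the opposite field. Glue the copy of $S_+$ in $P'$ to $S_+$ by $g$. The reflection $\psi\mapsto-\psi$ preserves the line field (\ref{line}), so we can glue the copy of $S_-$ to $S_-$ by the mirror image of $g$. Both maps are isotopic to the identity. The result is the double of $S^3\times[0,1]$, with a smooth field without zeros.

Consider a normal vector with bounded orbit. It vanishes if it is based on the attractor or on $\gamma$, by hyperbolicity. If it is based on $W^u(\gamma)\setminus\gamma$, it is tangent to $W^u(\gamma)$ and belongs to $L$, so again it vanishes. The same holds in $P'$.

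Every other orbit crosses $S_+$ or $S_-$. At the crossing, the vectors bounded in the future form the line $L$, and those bounded in the past form the image of $L$ under the gluing map. These lines are different by Lemma \ref{twist}. So the field is quasi-Anosov, and it is robustly expansive by \cite{MSS}.
\end{proof}

\end{document}
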